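\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem*{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corol}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H^{d-1}}
\newcommand{\CC}{\mathcal C}
\newcommand{\JJ}{\mathcal J}
\newcommand{\psub}{p_{\mathrm{sub}}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Propagation of the jump part of measures]{Second order rectifiability and propagation of the jump part of singular measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article is devoted to Radon measures that solve a wave equation, or more generally a system whose principal symbol is real and scalar and has a strictly convex characteristic cone. We study their jump part, that is, their rectifiable part of codimension one, with no assumption on the rest of the measure. The first main result is a gain of regularity: the jump part is carried by countably many characteristic hypersurfaces of class $C^2$. In particular, if $u\in BV$ and $\Box u$ is a measure, then the jump set of $u$ is $C^2$-rectifiable, and this is sharp. The second is a propagation of singularities theorem at the $L^1$ level: the jump part travels along entire bicharacteristics, through caustics, and its amplitude and polarisation obey the laws of geometric optics. We also find that almost every ray of the jump set has only focal points of even multiplicity. For instance, a $BV$ wave on an even-dimensional sphere that lives longer than $\pi$ has no jump. The proofs combine a blow-up along rays, compensated compactness for Schr\"odinger equations with different masses, and a Liouville theorem.\\
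MSC classification codes: primary 35A21, secondary 28A75, 35L05, 26B30.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The framework}
Let $\Omega\subset\R^d$ be open, with $d=n+2\geq3$, and let $\mu\in\mathcal M_{loc}(\Omega,\R^m)$ be a Radon measure. A standard exhaustion argument gives a countably $\HH$-rectifiable set $J$, unique up to a null set, and a density $\theta:J\to\R^m\setminus\{0\}$ such that
$$\mu-\theta\,\HH\llcorner J\ \perp\ \HH\llcorner M\qquad\text{for every $C^1$ hypersurface }M.$$
We call $\theta\,\HH\llcorner J$ the \emph{jump part} of $\mu$. We set $\theta=0$ outside $J$, and we denote by $\nu$ an approximate unit conormal to $J$. If $\mu=Du$ with $u\in BV$, then $J$ is the jump set $J_u$ and $\theta=[u]\otimes\nu$, where $[u]=u^+-u^-$, see \cite{AFP}.

The basic structure theorem for measures that solve a linear equation is the following.

\begin{thm}[De Philippis--Rindler \cite{DR}]
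If $\sum_{|\alpha|\leq k}A_\alpha\partial^\alpha\mu=0$, then at $|\mu|_s$-almost every point the polar $\frac{d\mu}{d|\mu|}$ lies in $\ker\sum_{|\alpha|=k}A_\alpha\xi^\alpha$ for some $\xi\neq0$.
\end{thm}

Banica and Burq \cite{BB} recast it as an elliptic regularity theorem for an $L^1$ wave front set, modelled on Dencker's polarisation set \cite{De}. Dimension bounds and rectifiability were obtained in \cite{ADHR}; see \cite{Ar,DGMV} for recent developments. These results describe the measure at one point at a time.

In microlocal analysis, elliptic regularity is followed by propagation of singularities. Banica and Burq raise this question for measures in \cite[Section 5]{BB}. They settle it for transport along one vector field, and for two coupled transport equations in the plane. In both cases the characteristic variety consists of hyperplanes. They point to the wave operator as an example for which the known invariance argument gives nothing.

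The classical theories do not fill this gap. The results on propagation of discontinuities, from Courant and Lax \cite{CL} to Rauch \cite{Ra19}, concern piecewise smooth solutions with a smooth front. Here $J$ may be dense and $\nu$ is only measurable, so the rays issued from $J$ need not sweep out a hypersurface, and the curvature in the transport equation is not defined. The theorems of H\"ormander and Dencker concern wave front sets in the $C^\infty$ or Sobolev sense, which do not distinguish a jump from an unbounded $L^1$ function. Finally, the wave propagator is not bounded on measures in two or more space dimensions \cite{Br,Ra86}, so one cannot split $\mu$ and follow the pieces separately.

\subsection{Fronts, convex points and the main results}
We consider an $m\times m$ system of order $k\geq2$, with smooth real coefficients and scalar principal symbol,
$$P=p(x,\partial)\,\mathrm{Id}+p_{k-1}(x,\partial)+\cdots,\qquad \psub:=p_{k-1}-\tfrac12\textstyle\sum_i\partial_{x_i}\partial_{\xi_i}p\ \mathrm{Id}.$$

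\begin{definition}
A \emph{front} is the zero set of a function $\varphi$, of class $C^2$ on an open subset of $\Omega$, such that $p(x,d\varphi)=0$ and $p_\xi(x,d\varphi)\neq0$.

A point $(x,\xi)$ with $p(x,\xi)=0$ and $p_\xi(x,\xi)\neq0$ is \emph{convex} if the Hessian $p_{\xi\xi}$ is definite on $\{\eta;\ p_\xi\cdot\eta=0\}/\R\xi$. We denote by $\CC$ the set of convex points, and we set $J_\CC:=\{x\in J;\ (x,\nu(x))\in\CC\}$.
\end{definition}

The Hessian passes to the quotient by Euler's identity. For the wave operator $\Box_g$ of a Lorentzian metric, every characteristic point is convex.

Our first main result says that the equation improves the regularity of $J$ by one full derivative.

\begin{theorem}\label{thC2}
Let $\mu\in\mathcal M_{loc}(\Omega,\R^m)$ satisfy
\begin{equation}\label{eqF}
P\mu=\sum_{|\alpha|<k}\partial^\alpha F_\alpha,\qquad F_\alpha\in\mathcal M_{loc}(\Omega,\R^m).
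\end{equation}
Then $p(x,\nu)=0$ almost everywhere on $J$, and $J_\CC$ is covered, up to an $\HH$-null set, by countably many fronts.
\end{theorem}

Only the second assertion is new. To state the propagation result, let $N=\{\varphi=0\}$ be a front. Let $(x(t),\xi(t))$ be the integral curve of the Hamiltonian field $H_p$ starting from $(x,d\varphi(x))$, and set
$$\JJ(t):=\det\frac{\partial x(t)}{\partial x}.$$
A time is \emph{focal} if $\JJ(t)=0$, and its \emph{multiplicity} is the corank of $\partial x(t)/\partial x$. Let $I_x$ be the largest interval containing $0$ on which the curve stays in $\CC$.

\begin{theorem}\label{thprop}
Let $\mu\in\mathcal M_{loc}(\Omega,\R^m)$ satisfy $P\mu=0$, and let $N$ be a front. For $\HH$-almost every $x\in N\cap J_\CC$ the following holds.
\begin{enumerate}
\item For almost every $t\in I_x$ we have $x(t)\in J$, the conormal $\nu(x(t))$ is parallel to $\xi(t)$, and $\Theta(t):=|\xi(t)|\,\theta(x(t))$ satisfies
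\begin{equation}\label{law}
\JJ\,\Theta\otimes\Theta=\omega\otimes\omega,\qquad\text{where}\quad \dot\omega+\psub(x(t),\xi(t))\,\omega=0,\quad\omega(0)=\Theta(0).
\end{equation}
\item Every focal time in $I_x$ has even multiplicity.
\end{enumerate}
By Theorem \ref{thC2}, this applies to almost every point of $J_\CC$.
\end{theorem}

\begin{rem}\label{remgen}\
\begin{enumerate}
\item The proofs use only local charts along the rays, so the results hold on manifolds. For $\Box_g$ we have $J_\CC=J$, and $I_x$ parametrises the whole inextendible null geodesic.
\item A system $L\mu=0$ is covered as soon as $\tilde LL$ has a scalar principal symbol for some differential system $\tilde L$. The Dirac system, the vacuum Maxwell system and isotropic elasticity are of this kind, and all their characteristic points are convex.
\item If $u\in BV_{loc}$ and $Pu=0$, then $\mu=(u,Du)$ solves a system with the same principal symbol. Hence Theorem \ref{thprop} applies to $J_u$.
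\item We make no claim about the diffuse (Cantor) part of $\mu_s$. At non-convex points we prove propagation only for bounded $BV$ solutions, see Theorem \ref{thdefect}.
\end{enumerate}
\end{rem}

\subsection{Consequences}
Let $(X,g)$ be a smooth Lorentzian manifold of dimension $d\geq3$. We begin with a hyperbolic counterpart of the $L^1$ elliptic regularity results of \cite{BB}.

\begin{theorem}\label{thBV}
If $u\in BV_{loc}(X)$ and $\Box_gu$ is a Radon measure, then $J_u$ is covered, up to an $\HH$-null set, by countably many null hypersurfaces of class $C^2$.
\end{theorem}

This includes the $BV$ solutions of any semilinear equation $\Box_gu=f(x,u)$ with $f(\cdot,u)\in L^1_{loc}$. Conversely, every front is locally the jump set of a function as in the theorem, see Section \ref{secex}. Next, Theorem \ref{thprop} has global consequences.

\begin{theorem}\label{thglobal}
Let $u$ be a Radon measure, or a $BV_{loc}$ function, that solves $Pu=0$ on $X$, where $P$ has the principal symbol of $\Box_g$.
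\begin{enumerate}
\item If $X$ is globally hyperbolic and $u$ has no jump near a Cauchy hypersurface, then $u$ has no jump on $X$.
\item If $X$ is the Minkowski space $\R^{1+2}$, the time slices of the fronts have zero curvature almost everywhere on the jump set. If $X=\R^{1+3}$, they are umbilic almost everywhere on the jump set.
\item If $X=I\times\mathbb S^{2l}$, where $I$ is an open interval of length greater than $\pi$, then $u$ has no jump.
\end{enumerate}
\end{theorem}

Finally, the law \eqref{law} is quadratic in $\theta$, like the transport law of a microlocal defect measure \cite{Ge,Ta}. For bounded solutions the jump actually is such a measure, and convexity is then not needed. For $u\in BV_{loc}\cap L^\infty_{loc}$ we define a matrix measure $\mathfrak m$ on $\Omega\times(\R^d\setminus\{0\})$ by
$$\int a\,d\mathfrak m:=\frac1{2\pi}\int_{J_u}\int_\R a(x,\lambda\nu)\,\frac{d\lambda}{\lambda^2}\ [u]\otimes[u]\,d\HH.$$

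\begin{theorem}\label{thdefect}
If $u\in BV_{loc}\cap L^\infty_{loc}(\Omega,\R^m)$ and $Pu=0$, then
$$H_p\mathfrak m+\psub\,\mathfrak m+\mathfrak m\,{}^t\psub=0.$$
\end{theorem}

\subsection{Sketch of the proof of Theorem \ref{thC2}}
Near a typical point of $J_\CC$, the measure $\mu$ is close in total variation to the area measure of a $C^1$ graph. We look at this graph in boxes of length $1$, width $r$ and height $r^2$, laid along a ray. This is the scaling of the paraxial approximation and of Penrose's plane wave limit \cite{Pe}. There are three difficulties.
\begin{itemize}
\item The rescaled graphs $f$ satisfy no derivative bound. However, $e^{i\lambda f}$ solves a Schr\"odinger equation of mass $\lambda$, up to errors that are small in $L^1$. Different masses have disjoint characteristic sets, and compensated compactness gives convergence in measure. The errors are handled by a weak $L^1$ estimate, an idea we take from \cite{Al,DR}.
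\item The limit is only measurable, and it may be infinite on part of the domain. A Liouville theorem shows that it is a characteristic plane. Convexity is used here and in the previous step.
\item The boxes point in directions that are not known in advance, so no covering theorem applies to them a priori. We choose them by a stopping time argument, and we prove along the way that their axes do not cross.
\end{itemize}
The outcome is a quadratic decay of the height, and hence second order rectifiability, as in Menne's theorem for varifolds \cite{Me}.

The plan is the following. Section \ref{secex} contains examples. Theorem \ref{thC2} is proved in Section \ref{secC2}, and Theorems \ref{thprop}, \ref{thBV} and \ref{thglobal} in Section \ref{secprop}. Section \ref{secdefect} deals with bounded solutions. The two results on Schr\"odinger equations needed in Section \ref{secC2} are proved in Section \ref{secS}, which is independent of the rest.

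\section{Examples}\label{secex}
The following examples show that the regularity $C^2$ is the right one, that convexity cannot be dropped in Theorem \ref{thC2}, and that focal points of even multiplicity do occur.

\begin{prop}
\begin{enumerate}
\item If $\{\varphi=0\}$ is a front for $\Box_g$, then $u=1_{\{\varphi>0\}}$ is in $BV_{loc}$ and $\Box_gu$ is a measure.
\item The operator $\partial_{y_1}\partial_{y_2}-\partial_s\partial_t$ on $\R^4$ has a measure solution whose jump set has positive measure and meets every $C^2$ hypersurface in a null set.
\item On $\R^{1+3}$ there is a measure solution of the wave equation whose jump crosses a focal point of multiplicity two.
\end{enumerate}
\end{prop}
\begin{proof}
For smooth $\chi$ the eikonal equation gives $\Box_g\chi(\varphi)=\chi'(\varphi)\Box_g\varphi$. Letting $\chi$ tend to the Heaviside function, we get $\Box_gu=(\Box_g\varphi)\,\delta(\varphi)$, which proves (1). For (2), take $\delta(s-h(y_1))$, where $h'$ is continuous and nowhere approximately differentiable. For (3), take $|x|^{-1}(\delta(t+|x|)-\delta(t-|x|))$.
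\end{proof}

\section{Proof of Theorem \ref{thC2}}\label{secC2}
Moving the lower order terms to the right, we see that each component of $\mu$ satisfies, with new measures $F_\alpha$,
\begin{equation}\label{weak}
\int p(x,\partial)\phi\,d\mu=\sum_{|\alpha|<k}\int\partial^\alpha\phi\,dF_\alpha,\qquad\phi\in C_c^\infty(\Omega).
\end{equation}
Thus we may assume that $m=1$. Let $M$ be a $C^1$ hypersurface. By differentiation of measures, almost every $x_0\in J\cap M$ is such that $\nu(x_0)$ is conormal to $M$ and
\begin{equation}\label{typical}
\bigl|\mu-\theta(x_0)\HH\llcorner M\bigr|(B(x_0,\rho))=o(\rho^{d-1}),\qquad|F_\alpha|(B(x_0,\rho))=O(\rho^{d-1}).
\end{equation}
Dilating \eqref{weak} at such a point gives $p(x_0,\partial)\,\HH\llcorner\nu(x_0)^\perp=0$, that is, $p(x_0,\nu(x_0))=0$.

For the second assertion we argue by contradiction. If it fails, then by exhaustion there is a set $J'\subset J_\CC$ of positive measure that meets every front in a null set. We may assume that $J'$ lies in a $C^1$ hypersurface $M$. We fix a density point $x_0\in J'$ of $J'$ in $M$ at which \eqref{typical} holds, and we take $x_0=0$.

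\subsection{Preliminaries}
We choose linear coordinates $x=(t,y,s)\in\R\times\R^n\times\R$, with dual variables $(\tau,\eta,\sigma)$, such that $\nu(0)$ is parallel to $ds$ and $p_\xi(0,\nu(0))$ is parallel to $\partial_t$. By convexity, after changing the sign of $p$ if necessary, we can arrange that
\begin{equation}\label{normal}
p(0,\xi)=\sum c^0_{a\beta}\,\tau^a\eta^\beta\sigma^{k-a-|\beta|}=\sigma^{k-2}(|\eta|^2-2\sigma\tau)+\bigl(\text{terms with }2a+|\beta|\geq3\bigr).
\end{equation}
Near $0$ we have $M=\{s=h(t,y)\}$, where $h$ and its gradient vanish at $0$. The relation $p(x;H,-v,1)=0$ defines a smooth function $H(x,v)$ near $(0,0)$, and $H(0,v)=\frac12|v|^2+O(|v|^3)$. A graph $s=S(t,y)$ of small slope is characteristic when $\partial_tS+H(t,y,S,\nabla_yS)=0$.

We now dilate by $1/\rho$ and normalise the measures, without changing notation. Each $x$-derivative of $p$ or $H$ then gains a factor $\rho$. Let $\mathfrak e$ be the projection, on the $(t,y)$ variables, of the restriction of
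$$|\mu-\delta(s-h(t,y))|+\sum_\alpha|F_\alpha|$$
to the box $(-1,1)\times B_3\times(-1,1)$. By \eqref{typical},
$$\varepsilon:=\rho+\|h\|_{C^1([-1,1]\times B_3)}+\mathfrak e(\R^{1+n})\longrightarrow0\qquad\text{as }\rho\to0.$$
In what follows $\delta$ also denotes a small parameter, and \emph{we always assume that $\varepsilon\leq\delta$ and $0<r\leq\delta^2$.}

A \emph{ray} is a solution $\gamma=(y(t),s(t),v(t))$, $|t|\leq1$, of the characteristic system
$$\dot y=H_v,\qquad\dot s=v\cdot H_v-H,\qquad\dot v=-H_y-vH_s.$$
It is \emph{admissible} if $|y(0)|\leq1$ and $|s(0)|+|v(0)|\leq\delta$. In that case $s,v,\dot y,\dot s$ are $O(\delta)$, and $\dot v,\ddot y,\ddot s$ and their derivatives are $O(\rho)$. We attach to $\gamma$ the function
$$S_\gamma(t,y):=s(t)+v(t)\cdot(y-y(t)).$$
Set $w=y-y(t)$ and $z=s-S_\gamma(t,y)$. The characteristic system says that $S_\gamma$ solves the eikonal equation to second order along the ray:
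\begin{equation}\label{eik}
\partial_tS_\gamma(t,y)+H(t,y,s,v(t))=O\bigl(\rho(|w|^2+|z|)\bigr).
\end{equation}
Given a second ray $\gamma'$, we define $W,V,b$ and $d_r$ by
$$y'(0)-y(0)=rW,\quad v'(0)-v(0)=rV,\quad s'(0)-S_\gamma(0,y'(0))=r^2b,\quad d_r(\gamma,\gamma'):=|V|+|b|.$$

\begin{lemma}\label{lemrays}
Let $\gamma$ be admissible. For $|t|\leq1$ and for $W,V,b,Y$ in a fixed bounded set,
\begin{align*}
r^{-1}(y'(t)-y(t))&=W+tV+O(\delta),\\
r^{-2}(S_{\gamma'}-S_\gamma)(t,y(t)+rY)&=b+V\cdot(Y-W)-\tfrac t2|V|^2+O(\delta).
\end{align*}
\end{lemma}
\begin{proof}
Evaluate $w$ and $z$ along $\gamma'$, and let $q=v'-v$. Since $H_{vv}=\mathrm{Id}+O(\delta)$, both $\dot w-q$ and $\dot q$ are $O(\delta(|w|+|q|+|z|))$. By \eqref{eik}, with $x'=(t,y',s')$,
\begin{align*}
\dot z&=q\cdot H_v(x',v')-H(x',v')+H(x',v)+O(\rho(|w|^2+|z|))\\
&=\tfrac12|q|^2+O(\delta(|w|^2+|q|^2+|z|)).
\end{align*}
Gronwall's lemma gives $q/r=V$, $w/r=W+tV$ and $z/r^2=b+\frac t2|V|^2$, up to $O(\delta)$. It remains to note that $(S_{\gamma'}-S_\gamma)(t,y(t)+rY)=z+q\cdot(rY-w)$.
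\end{proof}

\subsection{Blow-up along a ray}
Let $U=(-1,1)\times\R^n$. We define the rescaled graph and the tube
$$f_{\gamma,r}(t,Y):=r^{-2}(h-S_\gamma)(t,y(t)+rY),\qquad T(\gamma,r):=\{(t,y)\in U;\ |y-y(t)|<r\}.$$
We say that $(\gamma,r)$ is \emph{clean} if $\mathfrak e(T(\gamma,r/\delta))\leq\delta r^n$.

\begin{prop}\label{blowup}
Consider a sequence of parameters $(\delta_j,\rho_j,\gamma_j,r_j)$ with $\delta_j\to0$, $\gamma_j$ admissible and $(\gamma_j,r_j)$ clean, and let $f_j=f_{\gamma_j,r_j}$. Then along a subsequence, locally in measure on $U$, either $|f_j|\to\infty$, or
$$f_j\longrightarrow b+V\cdot Y-\tfrac t2|V|^2\qquad\text{for some }b\in\R,\ V\in\R^n.$$
\end{prop}

\begin{proof}
We omit the index $j$ when no confusion is possible.

\medskip\noindent{\bf Step 1: The rescaled equation.}
The change of variables $x\mapsto(t,w,z)$ preserves volume, and its derivatives of order at least two are $O(\rho)$. In the new variables, \eqref{weak} therefore keeps its form, with right-hand side measures bounded by $C(\sum|F_\alpha|+\delta|\mu|)$, and with principal symbol
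$$p\bigl(x;\ \tau-\dot y\cdot\eta-\sigma\partial_tS_\gamma,\ \eta-\sigma v,\ \sigma\bigr)=\sum c_{a\beta}(t,w,z)\,\tau^a\eta^\beta\sigma^{k-a-|\beta|}.$$
We have $c_{a\beta}=c^0_{a\beta}+O(\delta)$. The first coefficients are smaller:
\begin{equation}\label{coef}
c_{00}=O(\delta(|w|^2+|z|)),\qquad c_{0\beta}=O(\delta(|w|+|z|))\quad\text{if }|\beta|=1.
\end{equation}
The first bound is \eqref{eik}. For the second, the coefficient of $\eta_i\sigma^{k-1}$ is $p_{\eta_i}-\dot y_ip_\tau$, evaluated at $(x;-\partial_tS_\gamma,-v,1)$. It vanishes on the ray, because $p_\eta=p_\tau H_v$ there, and its derivatives in $(w,z)$ are $O(\rho)$.

Now put $w=rY$ and $z=r^2Z$, divide the measures by $r^n$, and multiply the equation by $r^{2k-2}$. The graph measure becomes $\Sigma_j=\delta(Z-f_j(t,Y))$. By cleanness, the rescaled $\mu-\Sigma_j$ and the rescaled right-hand side measures tend to zero in total variation on bounded sets. The principal term of index $(a,\beta)$ acquires the factor $r^{2a+|\beta|-2}$. A lower order term $\partial_t^a\partial_w^\beta\partial_z^l$ acquires a factor at most $r^{2a+|\beta|}$. Set
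$$D^{a\beta}:=r^{(2a+|\beta|-2)_+}\partial_t^a\partial_Y^\beta.$$
The negative powers of $r$ are absorbed by \eqref{coef}, and we obtain
\begin{equation}\label{rescaled}
\sum_{2a+|\beta|\geq2}c^0_{a\beta}\,D^{a\beta}\partial_Z^{k-a-|\beta|}\Sigma_j=\sum_{a+|\beta|+l\leq k}D^{a\beta}\partial_Z^lE^j_{a\beta l},
\end{equation}
where the measures $E^j_{a\beta l}$ tend to zero in total variation on bounded subsets of $U\times\R$.

\medskip\noindent{\bf Step 2: Reduction to Schr\"odinger equations.}
Along a subsequence, $\Sigma_j$ converges vaguely to $\varsigma_{t,Y}(dZ)\,dt\,dY$, where each $\varsigma_{t,Y}\geq0$ has mass at most one. Let $\psi_\lambda=\int e^{i\lambda Z}d\varsigma_{t,Y}$. Fix $\chi\in C_c^\infty((-2,2),[0,1])$ equal to $1$ on $[-1,1]$. Choose $R_j\to\infty$ so slowly that the $E^j_{a\beta l}$ tend to zero on $\{|Y|,|Z|\leq2R_j\}$, and that $\chi_j:=\chi(f_j/R_j)\overset*\rightharpoonup\psi_0$ in $L^\infty$. Then
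\begin{equation}\label{weaklim}
\chi_je^{i\lambda f_j}\overset*\rightharpoonup\psi_\lambda,\qquad\chi_j^2e^{i\lambda f_j}\overset*\rightharpoonup\psi_\lambda\qquad\text{for all }\lambda\in\R.
\end{equation}
Indeed, for fixed $R$ and large $j$ we have $\chi(f_j/R)\leq\chi_j^2\leq\chi_j$, and the weak limit of $\chi_j-\chi(f_j/R)$ tends to zero as $R\to\infty$.

Fix $\lambda\neq0$ and integrate \eqref{rescaled} in $Z$ against $\chi(Z/R_j)e^{i\lambda Z}$. The terms in which $\chi$ is differentiated involve functions of size $O(1/R_j)$. With $L_\lambda:=\Delta_Y+2i\lambda\partial_t$ and $\psi_{j,\lambda}:=\chi_je^{i\lambda f_j}$, formula \eqref{normal} gives
$$L_\lambda\psi_{j,\lambda}+\sum_{2a+|\beta|\geq3}c_{a\beta}(\lambda)D^{a\beta}\psi_{j,\lambda}=\sum_{a,\beta}D^{a\beta}e^j_{a\beta},$$
with constants $c_{a\beta}(\lambda)$ and measures $e^j_{a\beta}$ tending to zero locally in total variation.

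We remove the higher order terms by smoothing. Since $\|h\|_{C^1}\leq\delta$, we have $r|\nabla_Yf_j|+r^2|\partial_tf_j|=O(\delta)$ on bounded sets, and the same bound holds for $\psi_{j,\lambda}$. Let $\tilde\psi_{j,\lambda}$ be the mollification of $\psi_{j,\lambda}$ at scale $r^2$ in $t$ and $r$ in $Y$. Then $\tilde\psi_{j,\lambda}-\psi_{j,\lambda}=O(\delta)$. If $2a+|\beta|\geq3$, then $D^{a\beta}$ is $\partial_t$, or a second derivative in $Y$, composed with a nonempty product of operators $r^2\partial_t$ and $r\partial_{Y_i}$. This product sends $\tilde\psi_{j,\lambda}$ to a function of size $O(\delta)$. Combined with the mollification, it is also uniformly bounded from measures to $L^1$. Therefore
\begin{equation}\label{approxS}
L_\lambda\tilde\psi_{j,\lambda}=\sum_{2a+|\beta|\leq2}\partial_t^a\partial_Y^\beta g^j_{a\beta},\qquad g^j_{a\beta}\text{ smooth},\quad g^j_{a\beta}\to0\text{ in }L^1_{loc}.
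\end{equation}

\medskip\noindent{\bf Step 3: The compactness argument.}
By \eqref{approxS}, $L_\lambda\psi_\lambda=0$ on $U$ for every $\lambda\neq0$. Lemma \ref{orth} and \eqref{weaklim} give $\psi_{\lambda-\lambda'}=\psi_\lambda\overline{\psi_{\lambda'}}$ almost everywhere, for all distinct nonzero rationals $\lambda,\lambda'$. By continuity in $\lambda$, at almost every point $|\psi_\lambda|^2=\psi_0$ for all $\lambda$. Thus $\psi_0\in\{0,1\}$, and $\varsigma_{t,Y}$ is a Dirac mass where $\psi_0=1$. In other words, $\psi_\lambda=1_Ee^{i\lambda f}$ for a measurable set $E$ and a measurable real function $f$.

If $E$ is null, then $|f_j|\to\infty$ locally in measure. Otherwise, Proposition \ref{liouville} shows that $E$ has full measure and that $f$ has the stated form. Convergence to a Dirac Young measure is convergence in measure.
\end{proof}

We define the excess
$$\mathcal E(\gamma,r):=\int_{(-1,1)\times B_4}\min(|f_{\gamma,r}|,1)\,dt\,dY.$$
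Let $\kappa=1/100$. An affine function that is small in measure has small coefficients. So we can fix $\mathcal E_0\in(0,|B_4|]$ such that, for $|W|\leq1$,
\begin{equation}\label{affine}
\int_{(-1,1)\times B_1}\min\bigl(|b+V\cdot(Y-W)-\tfrac t2|V|^2|,1\bigr)\leq3\mathcal E_0\quad\Longrightarrow\quad|V|+|b|\leq\kappa.
\end{equation}

\begin{corol}\label{step}
If $\delta$ is small enough, the following holds for every admissible $\gamma$ with $\mathcal E(\gamma,r)\leq\mathcal E_0$.
\begin{enumerate}
\item If $(\gamma,r)$ is clean, there is a ray $\gamma'$ with $y'(0)=y(0)$, $d_r(\gamma,\gamma')\leq\kappa$ and $\mathcal E(\gamma',r/2)\leq\mathcal E_0$.
\item If a ray $\gamma'$ satisfies $\mathcal E(\gamma',r)\leq\mathcal E_0$, $|y'(0)-y(0)|\leq r$ and $d_r(\gamma,\gamma')\leq1$, then $d_r(\gamma,\gamma')\leq\kappa$.
\end{enumerate}
\end{corol}
\begin{proof}
If (1) fails along a sequence $\delta_j\to0$, apply Proposition \ref{blowup}. The bound $\mathcal E_0\leq|B_4|$ excludes the first alternative. The limit $\ell$ has $|V|+|b|\leq\kappa$ by \eqref{affine}. Let $\gamma_j'$ be the ray with parameters $(0,V,b)$ relative to $\gamma_j$. By Lemma \ref{lemrays},
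$$f_{\gamma_j',r_j/2}(t,Y)=4(f_j-\ell)\Bigl(t,\frac Y2+\frac{y_j'(t)-y_j(t)}{r_j}\Bigr)+O(\delta_j),$$
and the shift is bounded. This tends to zero in measure, which is a contradiction.

In (2), Lemma \ref{lemrays} gives $|y'(t)-y(t)|\leq3r$, so $T(\gamma,r)\subset T(\gamma',4r)$. By the triangle inequality and the same lemma, the integral in \eqref{affine} is at most $2\mathcal E_0+O(\delta)$.
\end{proof}

\subsection{The contradiction argument}
We now fix $\delta$ small, and we let $\rho$, hence $\varepsilon$, tend to zero. Let $r_i=2^{-i}\delta^2$.

For $y_0\in B(0,r_0/2)$, let $\gamma_0$ be the ray with initial data $(y_0,0,0)$. Then $\mathcal E(\gamma_0,r_0)\leq C\varepsilon/r_0^2\leq\mathcal E_0$ for small $\rho$. If $(\gamma_i,r_i)$ is clean, we take for $\gamma_{i+1}$ a ray given by Corollary \ref{step} (1). Otherwise we stop, and we set $r(y_0)=r_i$. At each step $v(0)$ changes by at most $\kappa r_i$, and $s(0)$ by at most $\kappa r_i^2$. In particular all these rays are admissible.

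\medskip\noindent{\bf Step 1: The rays do not cross.}
Let $(\gamma_i)$ and $(\gamma_i')$ be the chains issued from two points $y_0\neq y_0'$. Let $D=|y_0-y_0'|$, and let $i_*$ be the last index with $r_{i_*}\geq D$. Assume that both chains reach this index. We claim that $d_{r_i}(\gamma_i,\gamma_i')\leq\kappa$ for $i\leq i_*$. This is clear for $i=0$. If it holds for some $i<i_*$, the bounds on the increments give
$$d_{r_{i+1}}(\gamma_{i+1},\gamma_{i+1}')\leq\frac{3\kappa r_i}{r_{i+1}}+\frac{4\kappa r_i^2}{r_{i+1}^2}=22\kappa\leq1,$$
and Corollary \ref{step} (2) proves the claim for $i+1$.

Now let $\gamma$ and $\gamma'$ be members of the two chains with indices at least $i_*$, not necessarily equal. Summing the increments and using $r_{i_*}<2D$, we get
\begin{equation}\label{whitney}
\begin{gathered}
|v'(0)-v(0)|\leq5\kappa r_{i_*}\leq D/10,\\
|s'(0)-s(0)-v(0)\cdot(y_0'-y_0)|\leq6\kappa r_{i_*}^2\leq D^2.
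\end{gathered}
\end{equation}
Lemma \ref{lemrays}, with $r=D$, then yields
\begin{equation}\label{nocross}
|y'(t)-y(t)|\geq D/2\qquad\text{for }|t|\leq1.
\end{equation}

\medskip\noindent{\bf Step 2: Few chains stop.}
Consider the balls $B(y_0,2r(y_0)/\delta)$, for the points $y_0$ whose chain stops. By Vitali's lemma there is a disjoint subfamily whose fivefold dilates cover all these points. Two selected centres are at distance $D\geq2(r(y_0)+r(y_0'))/\delta$. Their stopping indices therefore exceed $i_*$, and \eqref{nocross} applies to their last rays $\gamma$ and $\gamma'$. It shows that the tubes $T(\gamma,r(y_0)/\delta)$ and $T(\gamma',r(y_0')/\delta)$ are disjoint. As the last pairs are not clean, $\delta\sum r(y_0)^n\leq\mathfrak e(\R^{1+n})\leq\varepsilon$.

Hence the points whose chain stops lie in an open set of measure at most $C\delta^{-n-1}\varepsilon$. For small $\rho$ there is thus a compact set $G$ of points with infinite chains such that $|G|\geq2c_0$, where $c_0>0$ does not depend on $\rho$.

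\medskip\noindent{\bf Step 3: Construction of fronts.}
For $y_0\in G$ the chain converges to a ray $\gamma=(y,s,v)$. At a time $t$ where $h(t,y(t))\neq s(t)$, we have $|f_{\gamma_i,r_i}(t,Y)|\to\infty$ for all $Y$. By Fatou's lemma these times have measure at most $\mathcal E_0/|B_4|\leq1$. Therefore
\begin{equation}\label{onM}
|\{t\in(-1,1);\ (t,y(t),s(t))\in M\}|\geq1.
\end{equation}
The limit rays satisfy \eqref{whitney} and \eqref{nocross}. By \eqref{whitney} and Whitney's extension theorem \cite[Chapter VI]{St}, the map $y_0\mapsto(s(0),v(0))$ is the restriction to $G$ of the $1$-jet of a $C^{1,1}$ function. A $C^{1,1}$ function agrees with a $C^2$ function outside a set of arbitrarily small measure \cite[3.1.15]{Fe}. So there are $S_0\in C^2$ and $G'\subset G$, with $|G'|\geq c_0$, such that $(s(0),v(0))=(S_0,\nabla S_0)(y_0)$ on $G'$. We may assume that every point of $G'$ is a density point of $G'$.

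The rays with data $(y_0,S_0(y_0),\nabla S_0(y_0))$ define a $C^1$ map $\Psi(t,y_0)=(t,y(t))$, for $y_0$ near $G'$. By \eqref{nocross}, $\Psi$ is injective on $(-1,1)\times G'$, and $|\det D\Psi|\geq2^{-n}$ there. By the method of characteristics, near any point of a ray issued from $G'$ the neighbouring rays sweep out the graph of a $C^2$ solution $S$ of the eikonal equation. This graph is locally a front: it suffices to solve $p(x,d\varphi)=0$ with data $s-S(t_1,y)$ at the time $t_1$ of that point. Hence the union of the rays issued from $G'$ is covered by countably many fronts, and it meets $J'$ in a null set.

By \eqref{onM} and the area formula, this union contains a part of $M$ whose projection in $(-1,1)\times B_3$ has measure at least $2^{-n}c_0$. But $x_0$ is a density point of $J'$, so the projection of $M\setminus J'$ in this set has measure tending to zero with $\rho$. This contradiction proves Theorem \ref{thC2}.\qed

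\section{Proof of Theorems \ref{thprop}, \ref{thBV} and \ref{thglobal}}\label{secprop}

\subsection{Transport on a front}
Let $P\mu=0$ and let $N=\{\varphi=0\}$ be a front. The vector field $\mathcal V=p_\xi(x,d\varphi)$ is $C^1$, and $\mathcal V\varphi=0$. We set
$$\mathcal T_\varphi:=\mathcal V+\tfrac12\Div\mathcal V-{}^t\psub(x,d\varphi).$$

\begin{lemma}\label{transport}
We have $\int_N\mathcal T_\varphi\phi\cdot d\mu=0$ for every test function $\phi$ supported in the domain of $\varphi$.
\end{lemma}
\begin{proof}
Let $\varphi_\epsilon$ be the mollification of $\varphi$ at scale $\sqrt\epsilon$, by a kernel whose first and second moments vanish. Locally uniformly, $\varphi_\epsilon\to\varphi$ in $C^2$, $\varphi_\epsilon-\varphi=o(\epsilon)$, $d\varphi_\epsilon-d\varphi=o(\sqrt\epsilon)$, and $\nabla^l\varphi_\epsilon=O(\epsilon^{1-l/2})$ for $l\geq2$. The map $\mathcal G(x)=(x,d\varphi(x))$ is $C^1$ and $p\circ\mathcal G=0$. Taylor's formula gives
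$$p'(\mathcal G(x))\bigl(\mathcal G(x+z)-\mathcal G(x)\bigr)=-\tfrac12p''(\mathcal G(x))\bigl(\mathcal G'(x)z,\mathcal G'(x)z\bigr)+o(|z|^2).$$
Averaging against the kernel, we get $p_\xi(x,d\varphi)\cdot(d\varphi_\epsilon-d\varphi)=o(\epsilon)$. Hence $p(x,d\varphi_\epsilon)=o(\epsilon)$.

Take $\chi\in C_c^\infty(\R)$ with $\chi^{(k-1)}(0)=1$, and expand $(-1)^k\,{}^tP\bigl(\epsilon^{k-1}\chi(\varphi_\epsilon/\epsilon)\phi\bigr)$. The coefficient of $\chi^{(k)}$ is $\epsilon^{-1}p(x,d\varphi_\epsilon)\phi=o(1)$. The coefficient of $\chi^{(k-1)}$ converges uniformly to $\mathcal T_\varphi\phi$. For $l\leq k-2$, the coefficient of $\chi^{(l)}$ is $O(\epsilon^{(k-1-l)/2})$. Since $\chi^{(k-1)}(\varphi_\epsilon/\epsilon)\to1_N$ pointwise, dominated convergence concludes.
\end{proof}

Take $C^1$ coordinates $(t,y,\varphi)$ in a box, with $y\in\R^n$, in which $\mathcal V=\partial_t$. Then $dx=\mathsf j\,dt\,dy\,d\varphi$, where $\mathsf j>0$ is continuous and $\partial_t\mathsf j=(\Div\mathcal V)\mathsf j$. Let $\mathcal U(t,y)$ be a continuous fundamental matrix of $\dot\omega+\psub\omega=0$. The lemma says that $\partial_t(\mu\llcorner N)=(\frac12\Div\mathcal V-\psub)\mu\llcorner N$. Thus $\mu\llcorner N=\mathsf j^{1/2}\,\mathcal U\,dt\otimes\varpi(dy)$ for a vector measure $\varpi$. If $\omega_0(y)\,dy$ is the absolutely continuous part of $\varpi$, we obtain
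\begin{equation}\label{local}
\mu=\Theta\,\delta(\varphi)+\mu',\qquad\Theta=\mathsf j^{-1/2}\,\mathcal U\,\omega_0(y),
\end{equation}
and $\Theta=|d\varphi|\,\theta$ almost everywhere on $N$. The projection of $|\mu'|$ on the variables $(y,\varphi)$ is singular with respect to $\mathcal H^n\llcorner\{\varphi=0\}$. Hence almost every $y_0$ is a Lebesgue point of $\omega_0$ and satisfies
\begin{equation}\label{rest}
|\mu'|(\{|y-y_0|+|\varphi|<r\})=o(r^n).
\end{equation}
We call the corresponding rays \emph{regular} for this box.

\subsection{Crossing a caustic}
We prove Theorem \ref{thprop}. We may assume that the graph of $d\varphi$ lies in $\CC$, and we label the rays of $N$ by a small transversal disc. If a Jacobi field $(\delta x,\delta\xi)$ is tangent to $\{p=0\}$, then by Euler's identity
\begin{equation}\label{liou}
\frac d{dt}(\xi\cdot\delta x)=(k-1)\,dp(\delta x,\delta\xi)=0.
\end{equation}
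At a non-focal time, $x\mapsto x(t)$ is a local $C^1$ diffeomorphism. By \eqref{liou}, the function $x(t)\mapsto\varphi(x)$ has differential $\xi(t)$. It is therefore $C^2$ and defines a front. We still call it $\varphi$. Countably many boxes cover the non-focal part of the flow, and almost every ray is regular for all of them. We fix such a ray. By \eqref{local}, on each interval of non-focal times $|\JJ|^{1/2}\Theta$ solves $\dot\omega+\psub\omega=0$.

Let $t_*\in I_x$ be focal. The Jacobi fields tangent to the graph of $d\varphi$ at time $0$ form a Lagrangian space. Let $K$ be the set of values $\delta\xi(t_*)$ of those fields for which $\delta x(t_*)=0$. Then $p_\xi\cdot K=0$, the values $\delta x(t_*)$ of all the fields fill the annihilator of $K$, and $\xi(t_*)\notin K$ by \eqref{liou}. By convexity, $p_{\xi\xi}$ is definite on $K$. A field with $\delta x(t_*)=0$ has $\delta\dot x(t_*)=p_{\xi\xi}\delta\xi(t_*)$, and therefore
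\begin{equation}\label{order}
\JJ(t)\sim c\,(t-t_*)^{\dim K},\qquad c\neq0.
\end{equation}
In particular focal times are isolated. It is now enough to show that if \eqref{law} holds on one side of $t_*$, then it holds on the other. Indeed, since $\omega\neq0$ is real, \eqref{law} forces $\Theta\neq0$ and $\JJ>0$, and then $\dim K$ is even by \eqref{order}.

We use a Gaussian beam for ${}^tP$ along a short arc around $t_*$. The construction of \cite{Ral}, which is unchanged for a system with scalar principal part, gives functions $w_\lambda=e^{i\lambda\Phi}(\phi_0+\lambda^{-1}\phi_1+\cdots)$, supported near the arc, with the following properties.
\begin{itemize}
\item ${}^tPw_\lambda=O(\lambda^{-d})$ uniformly as $\lambda\to+\infty$.
\item On the arc $\Phi=0$ and $d\Phi=\xi(t)$, and near it $\operatorname{Im}\Phi\geq c\operatorname{dist}(\cdot,\text{arc})^2$.
\item For an invertible complex matrix $\mathbf Z(t)$, the columns of $(\mathbf Z,\Phi''\mathbf Z)$ are Jacobi fields tangent to $\{p=0\}$.
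\item On the arc $\mathcal T_\Phi\phi_0=0$. That is, $\phi_0=(\det\mathbf Z)^{-1/2}e$, where $e$ is any prescribed real solution of $\dot e={}^t\psub e$.
\end{itemize}
Let $x_1$ be a linear coordinate that increases along the arc. Let $\zeta(x_1)$ be a cut-off equal to $1$ near $x(t_*)$, whose derivative is supported, along the arc, in one box on each side of $t_*$. We test $P\mu=0$ against $\zeta w_\lambda$, and we obtain
$$\lambda^{n/2}\int_{\operatorname{supp}\zeta'}e^{i\lambda\Phi}\bigl(\zeta'(x_1)\,p_{\xi_1}(x,d\Phi)\,\phi_0+O(\lambda^{-1})\bigr)\cdot d\mu\longrightarrow0.$$
The contribution of $\mu'$ tends to zero by \eqref{rest}. On the front we have $\Phi=\Phi-\varphi$, and this function vanishes to second order on the arc. Its Hessian $A(t)=\Phi''-\varphi''$ induces a form with positive definite imaginary part on
$$\mathcal W(t):=\ker\xi(t)/\R\dot x(t).$$
We give $\mathcal W(t)$ the volume form induced by $dx$, $\xi(t)$ and $\dot x(t)$. We rescale $y-y_0$ by $\lambda^{1/2}$ in \eqref{local}. Since the ray is regular, we find in the limit
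$$\int\frac{d\zeta}{dt}\,\Gamma(t)\,\phi_0\cdot\Theta\,dt=0,\qquad\Gamma(t):=\int_{\mathcal W(t)}e^{\frac i2A(t)(Y,Y)}\,dY.$$
As $\zeta$ is arbitrary, $\Gamma\,\phi_0\cdot\Theta$ takes the same constant value on both sides of $t_*$.

It remains to compute $\Gamma^2=(2\pi)^n/\det_{\mathcal W}(-iA)$. Let $\mathbf J=\partial x(t)/\partial x$. We normalise $\mathbf J$ and $\mathbf Z$ to be the identity at one non-focal time of the arc. Both matrices carry $\dot x$ to $\dot x$, and both preserve $\xi$ by \eqref{liou}. Hence they induce maps between the (complexified) spaces $\mathcal W$, with determinants $\det\mathbf J$ and $\det\mathbf Z$. The quantity $A(\mathbf Ju,\mathbf Zu')$ is the symplectic product of two Jacobi fields, so it is constant along the whole arc. Thus $\det_{\mathcal W}A\cdot\det\mathbf J\cdot\det\mathbf Z$ is a nonzero constant, and
$$(\Gamma\,\phi_0\cdot\Theta)^2=c\,\JJ\,(e\cdot\Theta)^2,$$
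with the same $c\neq0$ on both sides. Since $e\cdot\omega$ is constant, the identity $\JJ\,(e\cdot\Theta)^2=(e\cdot\omega)^2$ passes from one side to the other. As $e$ is arbitrary, this is \eqref{law}.\qed

\begin{rem}
The sign of $\JJ$ in \eqref{law} is the square of the classical Keller--Maslov phase shift. For a smooth front, an odd shift turns a Dirac mass into a principal value, which is not a measure.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thBV}]
In a chart, $\Box_g\partial_iu=\partial_i\Box_gu+[\Box_g,\partial_i]u$. The commutator has order two, so $\mu=Du$ satisfies \eqref{eqF} with $k=2$. We apply Theorem \ref{thC2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thglobal}]
By Remark \ref{remgen} we may assume that $u$ is a measure. Every inextendible null geodesic meets the Cauchy hypersurface, so (1) follows from Theorem \ref{thprop} (1).

Let $\kappa_1,\dots,\kappa_n$ be the principal curvatures of the time slice of a front, and let $t$ be the elapsed time. In Minkowski space $\JJ=\prod(1+\kappa_it)$. Thus every nonzero principal curvature has even multiplicity, which gives (2). On the sphere $\JJ=\prod(\cos t+\kappa_i\sin t)$. The focal times in a half-open interval of length $\pi$ have total multiplicity $n=2l-1$. One of them has odd multiplicity, which gives (3).
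\end{proof}

\section{On the jump of a bounded solution as a defect measure}\label{secdefect}
We prove Theorem \ref{thdefect}. The first step is a microlocal form of Poliakovsky's jump detection formula \cite{Po}. Let $a\in C_c^\infty(\Omega\times(\R^d\setminus\{0\}))$ be matrix valued. After a cut-off far from the support of $a$, we may assume that $u$ has compact support. We claim that
\begin{equation}\label{semicl}
\hbar^{-1}\langle a(x,\hbar D)u,u\rangle\longrightarrow\int\tr(a\,d\mathfrak m)\qquad\text{as }\hbar\to0.
\end{equation}
Let $a_l=a\,\xi_l/|\xi|^2$. Up to $o(1)$, the left-hand side equals $i\sum_l\int a_l(x,\hbar D)u\cdot d(\partial_lu)$. The functions $a_l(x,\hbar D)u$ are bounded by $C\|u\|_\infty$. They tend to zero at the Lebesgue points of $u$, and at jump points they tend to
$$\frac1{2\pi}\int_\R a_l(x,\lambda\nu)\,[u]\,\frac{d\lambda}{i\lambda}.$$
By the Federer--Vol'pert theorem \cite{AFP}, $|Du|$-almost every point is of one of these two kinds. Dominated convergence gives \eqref{semicl}.

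Thus $\mathfrak m$ is the semiclassical measure of $u_\hbar=\hbar^{-1/2}u$ on $\{\xi\neq0\}$. The Weyl symbol of $(\hbar/i)^kP$ is $p-i\hbar\psub+O(\hbar^2)$. The usual commutator argument then gives
$$\tfrac i\hbar\langle[p^w,a^w]u_\hbar,u_\hbar\rangle=\langle({}^t\psub\,a+a\,\psub)^wu_\hbar,u_\hbar\rangle+o(1).$$
The left-hand side tends to $\int\tr(H_pa\,d\mathfrak m)$, and the theorem follows.\qed

\section{Schr\"odinger equations with different masses}\label{secS}
Recall that $L_\lambda=\Delta_Y+2i\lambda\partial_t$. The first result is compensated compactness in the parabolic scaling, see \cite{AL,Pa}. We give the proof because the errors are controlled only in $L^1$.

\begin{lemma}\label{orth}
Let $\lambda\neq\lambda'$ be nonzero, and let $u_j\rightharpoonup u$ and $u_j'\rightharpoonup u'$ in $L^2_{loc}$ of an open subset of $\R^{1+n}$. Assume one of the following:
\begin{enumerate}
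\item $L_\lambda u_j=L_{\lambda'}u_j'=0$;
\item both sequences are bounded in $L^\infty$, and $L_\lambda u_j$ and $L_{\lambda'}u_j'$ have the form \eqref{approxS}.
\end{enumerate}
Then $u_j\overline{u_j'}\to u\overline{u'}$ in $\mathcal D'$.
\end{lemma}
\begin{proof}
The limits are exact solutions, so we may assume that $u=u'=0$. Let $\zeta$ be a real test function. Let $\Lambda=(1+\tau^2+|\eta|^4)^{1/2}$ and $m_\lambda=-(|\eta|^2+2\lambda\tau)/\Lambda$. Then
$$m_\lambda(D)(\zeta u_j)=\Lambda(D)^{-1}[L_\lambda,\zeta]u_j+\Lambda(D)^{-1}(\zeta L_\lambda u_j).$$
The commutator involves at most one derivative, in $Y$, and $(1+|\eta|)/\Lambda$ tends to zero at infinity. So the first term tends to zero in $L^2$.

In case (2) we also have to treat the second term. For $2a+|\beta|\leq2$, the multipliers $\tau^a\eta^\beta/\Lambda$ satisfy the parabolic Mikhlin conditions. They are therefore of weak type $(1,1)$ and bounded on $L^q$ for $1<q<\infty$ \cite{FR,Ri}. Hence $m_\lambda(D)(\zeta u_j)$ tends to zero in measure and is bounded in $L^{3/2}\cap L^4$. In both cases $m_\lambda(D)(\zeta u_j)\to0$ in $L^2$, and likewise $m_{\lambda'}(D)(\zeta u_j')\to0$.

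Since $\lambda\neq\lambda'$, the function $m_\lambda^2+m_{\lambda'}^2$ is bounded below at infinity. So $1=b_0+b\,m_\lambda+b'm_{\lambda'}$, where $b_0,b,b'$ are bounded and $b_0$ has compact support. Plancherel's formula gives $\int\zeta^2u_j\overline{u_j'}\to0$, and we conclude by polarisation.
\end{proof}

\begin{prop}\label{liouville}
Let $E\subset U=(-1,1)\times\R^n$ have positive measure, and let $f:E\to\R$ be measurable. Assume that $\psi_\lambda=1_Ee^{i\lambda f}$ solves $L_\lambda\psi_\lambda=0$ on $U$ for every $\lambda\neq0$. Then $E$ has full measure, and $f=b+V\cdot Y-\frac t2|V|^2$ for some $b$ and $V$.
\end{prop}

\begin{proof}
Let $Q_r=(-r^2,r^2)\times B_r$. For $c\in\R$, let $D_c$ be equal to $\min(|f-c|,1)$ on $E$ and to $1$ outside $E$. Let $e(r,c)$ be the average of $D_c^2$ over $Q_r$. We have pointwise
\begin{equation}\label{compare}
C^{-1}D_c^2\leq\int_0^1\bigl(1-\operatorname{Re}(e^{-i\lambda c}\psi_\lambda)\bigr)d\lambda.
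\end{equation}

\medskip\noindent{\bf Step 1: Decay.}
We show that there are $\vartheta,e_0\in(0,1)$ such that, for every solution $(E,f)$ on $Q_1$,
\begin{equation}\label{decay}
e(1,0)\leq e_0\quad\Longrightarrow\quad e(\vartheta,c)\leq\tfrac14e(1,0)\ \text{ for some }|c|\leq e(1,0)^{1/4}.
\end{equation}
Fix $\vartheta<1/4$, and suppose that \eqref{decay} fails for solutions $(E_j,f_j)$ with $0<e_j:=e(1,0)\to0$. Along a subsequence, $g_j:=e_j^{-1/2}f_j1_{E_j\cap\{|f_j|\leq1\}}$ converges weakly in $L^2(Q_1)$ to a function $g$ with $\|g\|_2^2\leq|Q_1|$. The solutions $e_j^{-1/2}(\psi_{j,\lambda}-1)$ are bounded in $L^2$, and they differ from $i\lambda g_j$ by $O(e_j^{1/2})$ in $L^1$. Thus $L_\lambda g=0$ for all $\lambda\neq0$. This means that $g$ is independent of $t$ and harmonic in $Y$. In particular $\tilde g:=g-g(0)$ satisfies $|\tilde g|\leq C\vartheta$ on $Q_{2\vartheta}$.

Let $c_j=e_j^{1/2}g(0)$ and $u_{j,\lambda}=e_j^{-1/2}(e^{-i\lambda c_j}\psi_{j,\lambda}-1)$. Then $L_\lambda u_{j,\lambda}=0$ and $u_{j,\lambda}\rightharpoonup i\lambda\tilde g$. The following identity holds both on and outside $E_j$:
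$$u_{j,\lambda}\overline{u_{j,-\lambda}}+u_{j,2\lambda}\overline{u_{j,\lambda}}=2e_j^{-1}\bigl(1-\operatorname{Re}(e^{-i\lambda c_j}\psi_{j,\lambda})\bigr).$$
Each product involves two different masses. By Lemma \ref{orth}, the left-hand side tends in $\mathcal D'$ to $-\lambda^2\tilde g^2+2\lambda^2\tilde g^2=\lambda^2\tilde g^2$. The right-hand side is nonnegative, and it is bounded in $L^1$ uniformly for $\lambda\in(0,1)$. We integrate in $\lambda$ and use \eqref{compare}. This gives $\limsup e_j^{-1}e(\vartheta,c_j)\leq C\vartheta^2$, where $C$ depends only on $n$. If $C\vartheta^2<1/4$, we have a contradiction.

\medskip\noindent{\bf Step 2: Flatness on an open set.}
The equations are invariant under translations, parabolic dilations and the addition of a constant to $f$. By Lebesgue's theorem for parabolic cylinders, we may translate so that $e(r,c)\to0$ as $r\to0$, for some $c$. Then, for small $r$, the smallness condition in \eqref{decay} holds on every translate of $Q_r$ centred in $Q_r$. We iterate \eqref{decay} at each such centre. The successive constants have summable increments, with a uniform bound. Hence almost every point of $Q_r$ belongs to $E$, and $f$ is essentially bounded on $Q_r$.

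We can now expand $L_\lambda e^{i\lambda f}=0$ in powers of $\lambda$ on $Q_r$. The first two orders give $\Delta f=0$ and $\Delta(f^2)=-4\partial_tf$. By the first equation, all the $Y$-derivatives of $f$ are locally bounded. The second then reads $\partial_tf=-\frac12|\nabla f|^2$. Applying $\Delta$, we get $|\nabla_Y^2f|^2=0$. It follows that $f=\ell:=b+V\cdot Y-\frac t2|V|^2$ on $Q_r$.

\medskip\noindent{\bf Step 3: Unique continuation.}
The bounded solution $\psi_\lambda-e^{i\lambda\ell}$ vanishes on an open cylinder $I\times B$. The only characteristic hyperplanes of $L_\lambda$ are the hyperplanes of constant $t$. By Holmgren's theorem \cite[Theorem 8.6.8]{Ho}, the solution vanishes on $I\times\R^n$. Taking the Fourier transform in $Y$, we see that it vanishes on $U$. As this holds for every $\lambda\neq0$, the proposition follows.
\end{proof}

\end{document}
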